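\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
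\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Traces and linear extension of smooth functions]{Traces and linear
extension of smooth functions on Ahlfors regular and arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Triebel--Lizorkin space, Besov space, Whitney extension problem,
Ahlfors regular set, local polynomial approximation}
\subjclass[2020]{46E35}

\begin{abstract}
We prove that the trace of $F^\alpha_{pq}(\R^n)$, $\alpha>0$, $1<p<\infty$,
$1\le q\le\infty$, on an arbitrary set admits a linear extension operator
whose norm is bounded independently of the set. This includes all Sobolev
spaces with $1<p<\infty$. For Ahlfors $d$-regular sets, $0<d<n$, we describe
the traces by local polynomial approximations and determine which Besov
spaces admit linear extension from every such set.
\end{abstract}
\maketitle

\section{Introduction}

Given a space of smooth functions on $\R^n$ and a set $E\subset\R^n$, one
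would like to describe the traces on $E$ and to extend them by a bounded
linear operator. For Besov spaces and Ahlfors $d$-regular sets, A.~Jonsson
and H.~Wallin \cite{JW} solved this problem when the trace is understood as a
jet. If only the values of a function are prescribed, then the missing
derivatives have to be recovered. P.~Shvartsman \cite{S} did this for $d=n$,
and L.~Ihnatsyeva and A.~V.~V\"ah\"akangas \cite{IV} for $n-1<d<n$, in both
the Besov and the Triebel--Lizorkin scale. Their operators rest on a Remez
inequality, which fails in general for $d\le n-1$. Less regular sets are
understood when the smoothness is below one; see A.~Chikalov \cite{C1} and
the references there.

For arbitrary sets, linear extension operators were constructed by
Yu.~Brudnyi and P.~Shvartsman \cite{BS} for smoothness of order at most two,
by C.~Fefferman \cite{F} for $C^{m,\omega}$, and by C.~Fefferman, A.~Israel
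and G.~Luli \cite{FIL} for Sobolev spaces of order $m$ with $p>n$. The range
$n/m<p\le n$ was left open. After work of Fefferman and Klartag \cite{FK} and
of Carruth and Israel \cite{CI}, the case $m=n=2$ was recently settled by
D.~Yang, W.~Yuan and Y.~Zhao \cite{YYZ}.

Our main result, Theorem \ref{thF}, removes every assumption on the set from
the Triebel--Lizorkin extension theorem of \cite{IV}: for all $\alpha>0$,
$1<p<\infty$, $1\le q\le\infty$ and $E\subset\R^n$, the trace of
$F^\alpha_{pq}(\R^n)$ on $E$ has a bounded linear extension operator. In
particular, linear Sobolev extension operators exist for all $m$, $n$ and
$1<p<\infty$, see Corollary \ref{sobolev}. When $\alpha p\le n$, traces are
taken quasi-everywhere. We obtain the same conclusion for the Zygmund spaces
of all orders.

For Besov spaces the corresponding statement is false. Let $0<d<n$,
$1\le p,q<\infty$ and $s=\alpha-(n-d)/p>0$. Theorem \ref{thB} states that
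$B^\alpha_{pq}(\R^n)$ admits linear extension from every $d$-set if and only
if
\[
q=p\qquad\text{or}\qquad d>n-1\qquad\text{or}\qquad s<1 .
\]
Thus the condition $d>n-1$ of \cite{IV} can be dropped when $q=p$, and it is
sharp when $q\ne p$ and $s\ge1$. Failure of linear extension was known in the
limiting case $s=0$, see \cite{P,C2}.

Section \ref{dsets} describes the traces on $d$-sets for all $0<d<n$. This
part is elementary and close in spirit to \cite{JW,J}. Section \ref{trees}
contains the key step, a linear selection theorem on trees for supremum norms
with arbitrary weights. In Section \ref{operator} we transfer it to $\R^n$
and show how to pass from supremum norms to $L^p$-norms. The extension
theorems are proved in Section \ref{theorems}, and the counterexample is
given in Section \ref{counter}. Our operators are obtained by separation and
compactness, so we get no counterpart of the sparse formulas in
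\cite{FIL,YYZ}.

Several ideas have earlier sources. The tree generated by the refinement
equation of splines appears in \cite{YYZ}, where it is combined with a scalar
extension theorem on trees. Convex sets of undetermined polynomials, and
induction on the number of free directions, are used in \cite{F,FS}.
Averaging over random partitions is a standard device in Lipschitz extension
\cite{LN}. Our minimax step resembles the treatment of $\ell^p$-norms in
oblivious routing \cite{ER}.

\section{Preliminaries}

\subsection{Notation}
Functions are real-valued. We fix $\alpha>0$ and an integer $k>\alpha$, and
let $\cP$ be the space of polynomials of degree less than $k$. Distances are
measured in the maximum norm, and $Q(x,r)$ is the closed ball in this norm.
The letter $c$ stands for constants depending only on the fixed parameters,
and $M$ is the non-centered maximal operator over closed cubes.

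Let $\cD_j$ consist of the half-open dyadic cubes with side length
$\ell(Q)=2^{-j}$, and let $\cD=\bigcup_{j\ge0}\cD_j$. For $Q\in\cD$, let
$Q^*$ be the concentric closed cube with side length $(2k+1)\ell(Q)$, and put
$|P|_Q=\max_{Q^*}|P|$. We write $R\to Q$ if $R,Q\in\cD$, $\ell(R)=2\ell(Q)$
and $Q^*\subset R^*$. In this case $R^*\subset3Q^*$. The dyadic parent $R$ of
$Q$ satisfies $R\to Q$, and $R^*$ is the union of the cubes $Q^*$ with
$R\to Q$.

Let $\varphi_Q\in C^k$ be the tensor product B-spline of order $2k+1$ with
support $Q^*$. These functions are non-negative and
$\sum_{Q\in\cD_j}\varphi_Q=1$. The refinement equation provides numbers
$\pi_{RQ}>0$, $R\to Q$, such that
\begin{equation}\label{refine}
\varphi_R=\sum_{Q:\,R\to Q}\pi_{RQ}\varphi_Q,\qquad
\sum_{R:\,R\to Q}\pi_{RQ}=1\quad(Q\notin\cD_0).
\end{equation}
Hence, for any polynomials $P_Q$,
\begin{equation}\label{telescope}
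\sum_{i\le j}\sum_{Q\in\cD_i}\varphi_Q\Big(P_Q-\sum_{R\to Q}\pi_{RQ}P_R\Big)
=\sum_{Q\in\cD_j}\varphi_QP_Q .
\end{equation}

\subsection{Function spaces in $\R^n$}
For $F\in L^1_{\rm loc}$ put
\[
\omega_Q(F)=\inf_{P\in\cP}\fint_{3Q^*}|F-P|\quad(Q\notin\cD_0),\qquad
\omega_Q(F)=\fint_{3Q^*}|F|\quad(Q\in\cD_0).
\]
Let $P_QF$ be the $L^2(Q)$-orthogonal projection onto $\cP$, extended to
$L^1(Q)$. Since $|P_QF|_Q\le c\fint_Q|F|$, we have
\begin{equation}\label{proj}
\fint_{3Q^*}|F-P_QF|\le c\,\omega_Q(F),\qquad
|P_QF-P_RF|_Q\le c\,\omega_Q(F)\quad(R\to Q).
\end{equation}
For a non-negative sequence $a=(a_Q)_{Q\in\cD}$ define
\[
\|a\|_{\bb_{pq}}=\Big\|\Big(2^{j(\alpha-n/p)}
\|(a_Q)_{Q\in\cD_j}\|_{\ell^p}\Big)_{j\ge0}\Big\|_{\ell^q},\qquad
\|a\|_{\ff_{pq}}=\Big\|\,\|(\ell(Q)^{-\alpha}a_Q\chi_Q)_{Q}\|_{\ell^q}\Big\|_p .
\]
Throughout, $1\le q\le\infty$, with $1\le p\le\infty$ in the Besov case and
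$1<p<\infty$ in the Triebel--Lizorkin case. We use two standard facts, see
\cite[Section 3.5]{T} and \cite{FJ,HN}. First, $B^\alpha_{pq}$ and
$F^\alpha_{pq}$ are characterized by local approximations, and we may take
\[
\|F\|_{B^\alpha_{pq}}=\|\omega(F)\|_{\bb_{pq}},\qquad
\|F\|_{F^\alpha_{pq}}=\|\omega(F)\|_{\ff_{pq}}
\]
as their norms. Second, by the estimate for sums of smooth atoms,
\begin{equation}\label{atoms}
\Big\|\sum_Q\varphi_QV_Q\Big\|_{F^\alpha_{pq}}\le
c\,\|(|V_Q|_Q)\|_{\ff_{pq}},\qquad V_Q\in\cP,
\end{equation}
and likewise for $B^\alpha_{pq}$ and $\bb_{pq}$. Recall that
$F^\alpha_{pp}=B^\alpha_{pp}$ and $F^m_{p2}=W^{m,p}$. By \eqref{telescope}
and \eqref{proj},
\begin{equation}\label{Lambda}
F=\sum_Q\varphi_Q\Lambda_QF,\qquad
\Lambda_QF:=P_QF-\sum_{R\to Q}\pi_{RQ}P_RF,\qquad
|\Lambda_QF|_Q\le c\,\omega_Q(F).
\end{equation}

\subsection{Pointwise values}
Let $\bar F(x)=\lim_{r\to0}\fint_{Q(x,r)}F$ whenever the limit exists. For a
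sequence $a$, let $a_j(x)$ be the sum of the $a_Q$ with $Q\in\cD_j$ and
$x\in Q^*$. If $a=\omega(F)$, we write $\omega_j(F,x)$. Call $x$ a
\emph{good point} for $a$ if there are $\delta>0$ and
$0\le g\in L^1_{\rm loc}$ such that
\[
a_Q\le\ell(Q)^\delta\fint_Qg\quad(Q\in\cD),\qquad
I_\delta g(x):=\sum_{j\ge0}2^{-j\delta}\fint_{Q(x,2^{-j})}g<\infty .
\]
At such a point $\sum_ja_j(x)<\infty$.

\begin{lem}\label{points}
{\rm(i)} If $\sum_i\omega_i(F,x)<\infty$, then $\bar F(x)$ exists and
\[
|\bar F(x)-P_QF(x)|\le c\sum_{i\ge j}\omega_i(F,x)
\qquad\text{whenever }Q\in\cD_j,\ x\in Q^*.
\]
{\rm(ii)} If $F=\sum\varphi_QV_Q$ and $x$ is good for $(|V_Q|_Q)$, then
$\bar F(x)=\sum\varphi_Q(x)V_Q(x)$.
\end{lem}

\begin{proof}
(i) Choose $Q=Q_j\to Q_{j+1}\to\cdots$ with $x\in Q_i^*$. By \eqref{proj},
the numbers $P_{Q_i}F(x)$ converge to a limit $y$ which obeys the asserted
estimate. By Markov's inequality, the oscillation of $P_{Q_i}F$ on $3Q_i^*$
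is at most $c2^{j-i}|P_QF|_Q+c\sum_{j<l\le i}2^{l-i}\omega_l(F,x)$, which
tends to zero. Thus $\fint_{3Q_i^*}|F-y|\to0$.

(ii) The average of $\sum_{Q\in\cD_j}\varphi_Q|V_Q|$ over $Q(x,r)$ is at most
$c2^{-j\delta}\fint_{Q(x,c\max(r,2^{-j}))}g$. Uniformly in $r<2^{-N}$, the
sum of these bounds over $j\ge N$ is controlled by a tail of $I_\delta g(x)$.
The levels $j<N$ form a continuous function.
\end{proof}

\subsection{Ahlfors regular sets and traces}\label{settings}
A closed set $S$ is a \emph{$d$-set} if $\cH^d(S\cap Q(x,r))$ is comparable
to $r^d$ for $x\in S$ and $0<r\le1$. For $1<p<\infty$, a set is \emph{polar}
if it is contained in $\{I_\alpha g=\infty\}$ for some $0\le g\in L^p$. These
are the sets of zero Bessel capacity $C_{\alpha,p}$
\cite[Section 2.3]{AH}. If $\alpha p>n$, only the empty set is polar.

We work in three settings. Each specifies a space $X$, a set $E$, and the
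meaning of ``a.e.\ on $E$''.
\begin{itemize}
\item[(T1)] $X=F^\alpha_{pq}$, the set $E$ is arbitrary, and polar sets are
neglected.
\item[(T2)] $X=B^\alpha_{\infty\infty}$, the set $E$ is arbitrary, and
nothing is neglected.
\item[(T3)] $X=F^\alpha_{pq}$ or $B^\alpha_{pq}$ with $p<\infty$, the set
$E=S$ is a $d$-set with $0<d<n$ and $s:=\alpha-(n-d)/p>0$, and
$\cH^d$-null sets are neglected.
\end{itemize}
In each setting, a.e.\ point of $E$ is good for a given element $a$ of the
sequence space of $X$. To see this, take
$g=\sup_Q\ell(Q)^{-\delta}a_Q\chi_Q\in L^p$, with $\delta=\alpha$ in (T1) and
(T2). In (T3) take $(n-d)/p<\delta<\alpha$ and use
$\|\fint_{Q(\cdot,r)}g\|_{L^p(S)}\le cr^{(d-n)/p}\|g\|_p$ for $r\le 1$.

Thus the trace $F|_E:=\bar F|_E$ of $F\in X$ is defined a.e.\ on $E$. We put
$J=\{F\in X:F|_E=0\}$ and give $X|_E=X/J$ the quotient norm. An
\emph{extension operator} is a right inverse of $F\mapsto F|_E$.

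In setting (T3), let $\cC_j=\{Q\in\cD_j:Q^*\cap S\ne\emptyset\}$ and
$\cC=\bigcup_j\cC_j$. Then
\begin{equation}\label{level}
\|\omega_j(F,\cdot)\|_{L^p(S)}\le c2^{-js}b_j(F,S),\qquad
b_j(F,S):=2^{j(\alpha-n/p)}\Big(\sum_{Q\in\cC_j}\omega_Q(F)^p\Big)^{1/p}.
\end{equation}
Since $S$ is porous, there are cubes $r(Q)\subset Q$, $Q\in\cC$, with bounded
overlap such that $\|\sum a_Q\chi_Q\|_p\le c\|\sum a_Q\chi_{r(Q)}\|_p$ for
$a_Q\ge0$ and $1<p<\infty$, see \cite[Section 2.4]{IV}. Consequently
\begin{equation}\label{porous}
\|a\|_{\ff_{pq}}\simeq\|a\|_{\bb_{pp}}\qquad\text{if $a$ is supported on }\cC .
\end{equation}

\section{Besov spaces on $d$-sets}\label{dsets}

When $d\le n-1$, polynomials that approximate a function well on neighboring
cubes need not be close to each other. We therefore include their differences
in the norm. Remark \ref{fails} shows that some such change is necessary.

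\begin{dfn}
In setting (T3), let $1\le u\le p$. For $f\in L^u_{\rm loc}(S)$ and
polynomials $P_Q\in\cP$, $Q\in\cC$, put
\[
\mathcal E_Q=\Big(\ell(Q)^{-d}\int_{Q^*\cap S}|f-P_Q|^u\,d\cH^d\Big)^{1/u}
+\max_{R\to Q}|P_Q-P_R|_Q ,
\]
where the last term means $|P_Q|_Q$ if $Q\in\cD_0$. The space
$\mathbb B^s_{pq}(S)$ is defined by the norm
\[
\|f\|_{\mathbb B^s_{pq}(S)}=\inf_{(P_Q)}\Big\|\Big(2^{js}
\Big(\sum_{Q\in\cC_j}2^{-jd}\mathcal E_Q^p\Big)^{1/p}\Big)_{j\ge0}\Big\|_{\ell^q}.
\]
\end{dfn}

\begin{thm}\label{trace}
In setting {\rm(T3)} we have $B^\alpha_{pq}|_S=\mathbb B^s_{pq}(S)$ and
$F^\alpha_{pq}|_S=\mathbb B^s_{pp}(S)$, with equivalent norms.
\end{thm}

\begin{proof}
If $f=F|_S$, choose $P_Q=P_QF$. H\"older's inequality, Lemma \ref{points},
\eqref{proj} and \eqref{level} give
\[
2^{js}\Big(\sum_{Q\in\cC_j}2^{-jd}\mathcal E_Q^p\Big)^{1/p}
\le c\sum_{i\ge j}2^{(j-i)s}b_i(F,S).
\]
Young's inequality yields the restriction estimate; in the Triebel--Lizorkin
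case we also use \eqref{porous}.

Conversely, given nearly optimal $(P_Q)$, let
$F=\sum_{Q\in\cC}\varphi_Q(P_Q-\sum_{R\to Q}\pi_{RQ}P_R)$. As
$s-d/p=\alpha-n/p$, the required bound for $F$ follows from \eqref{atoms} and
\eqref{porous}. By \eqref{telescope}, the partial sums equal
$\sum_{Q\in\cC_j}\varphi_QP_Q$ on $S$. Their distance to $f$ in $L^1$ of a
bounded part of $S$ is $O(2^{-js})$. Hence $F|_S=f$ by Lemma \ref{points}.
\end{proof}

In particular, for $d>n-1$ and $q<\infty$ the space $\mathbb B^s_{pq}(S)$
coincides with the Besov space of \cite{IV}.

\section{Linear selection on trees}\label{trees}

Let $\cT$ be a finite tree with root $o$, and let $t^-$ be the parent of
$t\ne o$. A \emph{field} is a map $\cT\to\R^D$. We use the maximum norm
$|\cdot|$ on $\R^D$ and the corresponding operator norm. Suppose that we are
given integers $k_1,\dots,k_D\in[0,k-1]$, called degrees, and matrices
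\[
A_t=\operatorname{diag}(2^{-k_1},\dots,2^{-k_D})+N_t+Z_t,\qquad t\ne o,
\]
such that, for a constant $K$,
\begin{equation}\label{class}
(N_t)_{ij}=0\ \text{ unless }k_i<k_j,\qquad \|N_t\|\le K,\qquad
\sum_{t}\|Z_t\|\le K\ \text{ along every branch}.
\end{equation}
For a field $v$ write $\partial v_t=v_t-A_tv_{t^-}$. Suppose also that we are
given numbers $a_t>0$ and a non-empty compact convex symmetric set $\cU$ of
fields with $|\partial u_t|\le a_t$ for all $u\in\cU$ and $t\neq o$. Put
\[
\sigma_t=\{u_t:u\in\cU\},\qquad r_t=\max_{v\in\sigma_t}|v|,\qquad
\theta_t=\frac{a_t}{a_t+r_t}.
\]
Note that $A_t\sigma_{t^-}\subset\sigma_t+[-a_t,a_t]^D$. All these data
restrict to any connected subset of $\cT$. We call such a subset a
\emph{piece}; its root is its vertex nearest to $o$.

\begin{dfn}
A \emph{$C$-filter}, $C\ge1$, is a linear map $\lambda\mapsto G$ of fields
with $G_o=\lambda_o$ and the following property. Whenever a field $F$
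satisfies
\begin{equation}\label{feasible}
|\partial F_t|\le a_t\quad(t\ne o),\qquad
\lambda_t-F_t\in\sigma_t\quad(t\in\cT),
\end{equation}
we have $|\partial G_t|\le Ca_t$ for $t\neq o$ and $G_t-F_t\in C\sigma_t$ for
all $t$.
\end{dfn}

\begin{thm}\label{filter}
There is a $C$-filter with $C$ depending only on $D$, $k$ and $K$.
\end{thm}

We first give two ways of assembling filters from pieces. In the proofs, $F$
denotes any field satisfying \eqref{feasible}.

\begin{lem}\label{glue}
Suppose that $\cT$ is partitioned into pieces having $C$-filters, and that
every branch meets at most $N$ pieces. Then $\cT$ has a $C'$-filter with
$C'=C'(C,N,D)$.
\end{lem}

\begin{proof}
We define $G$ piece by piece, starting at $o$. Let $t\ne o$ be the root of a
piece, and suppose that $G_{t^-}-F_{t^-}\in L\sigma_{t^-}$ with $L\ge1$. Then
$v=A_tG_{t^-}$ satisfies $v-F_t\in2L(\sigma_t+[-a_t,a_t]^D)$.

Consider the John ellipsoid of $\sigma_t$ in its linear span. Let $\Gamma$ be
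the orthogonal projection whose kernel is spanned by the semi-axes longer
than $a_t$. With $c=c(D)$,
\[
\Gamma\sigma_t\subset c\,(\sigma_t\cap[-a_t,a_t]^D),\qquad
(I-\Gamma)(\sigma_t+[-a_t,a_t]^D)\subset c\,\sigma_t .
\]
Thus $G_t:=v+\Gamma(\lambda_t-v)$ satisfies $|\partial G_t|\le cLa_t$ and
$G_t-F_t\in cL\sigma_t$. Now apply the filter of the piece to $\lambda$, with
$\lambda_t$ replaced by $G_t$. By homogeneity, the required estimates hold on
the piece with constant $cCL$. Along a branch this loss occurs at most $N$
times.
\end{proof}

\begin{lem}\label{reset}
Suppose that there is a $C$-filter on every piece in which
$\sum\theta_t\le1$ along each branch, the root being omitted. Then $\cT$ has
a $(2C+1)$-filter.
\end{lem}

\begin{proof}
Let $\Theta_t$ be the sum of $\theta$ along the path from $o$ to $t$, with
$o$ omitted. Choose $\eta$ uniformly in $[0,1)$, and cut the edge above $t$
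if $\lfloor\Theta_t+\eta\rfloor>\lfloor\Theta_{t^-}+\eta\rfloor$. This
happens with probability $\theta_t$. Each resulting piece has a $C$-filter,
and we apply these filters separately to $\lambda$. Then
$G_t-F_t\in C\sigma_t$ everywhere, and $|\partial G_t|\le Ca_t$ on uncut
edges. On a cut edge $G_t=\lambda_t$, so
\[
|\partial G_t|=|\lambda_t-F_t+\partial F_t-A_t(G_{t^-}-F_{t^-})|
\le(C+1)(r_t+a_t).
\]
Since $\theta_t(r_t+a_t)=a_t$, the average over the finitely many partitions
is a $(2C+1)$-filter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filter}]
We use induction on $D$, the case $D=0$ being trivial. Let $\eps=2^{-k-5}$.

\emph{Step 1: reductions.} Multiplying the $i$th coordinate by $L^{k_i}$,
with $L=L(k,K)$ large, we may assume that $\|N_t\|\le\eps$. This changes $K$
and $a_t$ by bounded factors. By Lemma \ref{reset}, we may assume that
$\sum\theta_t\le1$ along branches. Next, cut wherever the accumulated sum of
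$\theta_t+\|Z_t\|$ passes a multiple of $\eps$. By Lemma \ref{glue}, we may
assume that
\[
\sum_t(\theta_t+\|Z_t\|)\le\eps\qquad\text{along every branch},
\]
and that $\cT\ne\{o\}$. Then $a_t\le2\theta_tr_t$ and
$r_t\le(1+2\eps)r_{t^-}+a_t$, whence $0<r_t\le2r_{t^-}$. For $u\in\cU$ it
follows that
\begin{equation}\label{motion}
|u_{t,j}-2^{-k_j}u_{t^-,j}-(N_tu_{t^-})_j|\le\eps_tr_{t^-},\qquad
\eps_t:=4\theta_t+\|Z_t\|,
\end{equation}
and $2^{k+1}\sum\eps_t\le1/4$ along branches.

\emph{Step 2: choice of a pivot.} Choose $w\in\cU$ and $i$ with
$w_{o,i}=r_o$. Put $m_t=2^{-k_i|t|}r_o$, where $|t|$ is the depth of $t$. Let
$\cT_0$ be the largest piece containing $o$ on which $r_t\le2m_t$. Define
\[
h_t=m_t^{-1}\max\{|u_{t,j}|:u\in\cU,\ k_j>k_i\},
\]
with $h_t=0$ if there is no such $j$. If $t^-\in\cT_0$, then \eqref{motion}
gives $h_t\le\frac34h_{t^-}+2^{k+1}\eps_t$ and
\[
\Big|\frac{u_{t,j}}{m_t}-\frac{u_{t^-,j}}{m_{t^-}}\Big|
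\le2^k\eps h_{t^-}+2^{k+1}\eps_t\qquad(u\in\cU,\ k_j=k_i).
\]
Since $h_o\le1$, we get $h_t\le5/4$ and $\sum h_t\le5$ along branches. The
right-hand sides of the last display then add up to less than $1/2$.
Therefore, on $\cT_0$ and at the children of its vertices,
\[
w_{t,i}\ge m_t/2,\qquad |u_{t,j}|\le3m_t/2\quad(u\in\cU,\ k_j\ge k_i).
\]
At a child $t\notin\cT_0$ we have $r_t>2m_t$, so $r_t$ is attained in a
coordinate of degree less than $k_i$. Repeat the construction with each such
$t$ as the root. The degree of the pivot drops each time, so a branch meets
at most $k$ pieces. By Lemma \ref{glue}, we may assume that $\cT=\cT_0$.

\emph{Step 3: elimination of the pivot.} For $v\in\R^D$ let
\[
\xi_t(v)=v_i/w_{t,i},\qquad \Pi_tv=v-\xi_t(v)w_t .
\]
Then $\Pi_t$ projects onto $\{v_i=0\}=\R^{D-1}$. As $w_{t,i}\ge r_t/4$, we
have $|\xi_t|\le4$ on $\sigma_t$, $\|\Pi_t\|\le5$ and
$\Pi_t\sigma_t\subset5\sigma_t$. For $v\in\R^{D-1}$ define
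\[
A_t'v:=\Pi_tA_tv=\operatorname{diag}(2^{-k_j})v+N_tv
-(N_tv)_i\,\frac{w_t}{w_{t,i}}+\Pi_tZ_tv .
\]
The number $(N_tv)_i$ depends only on coordinates of degree greater than
$k_i$. So the coordinates of $w_t/w_{t,i}$ of degree at most $k_i$ contribute
a bounded matrix of the same triangular form as $N_t$. The other coordinates
are at most $2h_t$ in absolute value, and their contribution is summable
along branches. Hence the matrices $A'_t$ satisfy \eqref{class} in dimension
$D-1$, with a bounded constant.

Let $\partial'$ be the corresponding difference operator. Since
$\Pi_tA_tw_{t^-}=-\Pi_t\partial w_t$, every field $v$ satisfies
\begin{equation}\label{commute}
\Pi_t\partial v_t=\partial'(\Pi v)_t+\xi_{t^-}(v_{t^-})\,\Pi_t\partial w_t .
\end{equation}
In particular $|\partial'(\Pi u)_t|\le25a_t$ for $u\in\cU$. By induction
there is a filter for the data $A_t'$, $25a_t$ and $\Pi\cU$.

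Given $\lambda$, define an $\R^{D-1}$-valued field $H$ by $H_o=0$ and
$\partial'H_t=-\xi_{t^-}(\lambda_{t^-})\Pi_t\partial w_t$. Let $G'$ be the
image of $\Pi\lambda-H$ under the reduced filter. Finally, define $G$
recursively by
\[
G_o=\lambda_o,\qquad \Pi_tG_t=G'_t+H_t,\qquad(\partial G_t)_i=0 .
\]
All these operations are linear in $\lambda$.

By \eqref{commute}, the pair $\Pi\lambda-H$, $\Pi F-H$ satisfies
\eqref{feasible} for the reduced data. Hence $|\partial'G'_t|\le ca_t$, and
$e=G-F$ satisfies $\Pi_te_t\in c\sigma_t$. Put $\zeta_t=\xi_t(e_t)$, so that
$|\zeta_o|\le4$. The equation $(\partial G_t)_i=0$ gives
\[
\zeta_t=\big(1-\xi_t(\partial w_t)\big)\zeta_{t^-}
+\xi_t(A_t\Pi_{t^-}e_{t^-})-\xi_t(\partial F_t).
\]
Here $|\xi_t(\partial w_t)|$ and $|\xi_t(\partial F_t)|$ are at most
$8\theta_t$. The middle term is at most $c(h_{t^-}+\|Z_t\|)$ in absolute
value, because the $i$th coordinate of $\Pi_{t^-}e_{t^-}\in c\sigma_{t^-}$
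vanishes. All these bounds are summable along branches. Thus $|\zeta_t|\le c$
and $e_t=\Pi_te_t+\zeta_tw_t\in c\sigma_t$. Using \eqref{commute} once more,
\[
\partial G_t=\Pi_t\partial G_t
=\partial'G'_t+\xi_{t^-}(G_{t^-}-\lambda_{t^-})\,\Pi_t\partial w_t ,
\]
and so $|\partial G_t|\le ca_t$.
\end{proof}

\section{Extension operator}\label{operator}

We work in any of the settings (T1)--(T3). Let $Y\subset X$ be a
finite-dimensional subspace. A linear map $T:Y\to X$ is called
\emph{admissible} if $T=0$ on $Y\cap J$ and $TF-F\in J$ for all $F\in Y$.

\subsection{Construction for a given weight}\label{weighted}
A \emph{chain} is a sequence $t=(Q_0\to\dots\to Q_j)$ with $Q_0\in\cD_0$. We
write $|t|=j$, $Q_t=Q_j$ and $\pi(t)=\prod_i\pi_{Q_{i-1}Q_i}$. Deleting the
last cube gives the parent $t^-$. Quantities indexed by $t^-$ are understood
to be zero if $|t|=0$. The chains form a forest, as in
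\cite[Section 3]{YYZ}, and $\sum_{Q_t=Q}\pi(t)=1$ by \eqref{refine}.

Let $a$ be a positive sequence for which a.e.\ point of $E$ is good. Suppose
that the norm $\|F\|_a=\sup_Q\omega_Q(F)/a_Q$ is finite on $Y$. Put
\[
U=\{u\in Y\cap J:\|u\|_a\le1\},\qquad \sigma_Q=\{P_Qu:u\in U\}.
\]

\begin{prop}\label{fields}
There are linear maps $G_t:Y\to\cP$ vanishing on $Y\cap J$ such that, for
$\|F\|_a\le1$ and $Q=Q_t$,
\[
|G_tF-G_{t^-}F|_Q\le ca_Q,\qquad G_tF-P_QF\in c\,\sigma_Q .
\]
The constant $c$ depends only on $n$ and $k$.
\end{prop}

\begin{proof}
Let $D=\dim\cP$. Give the span of $\sigma_Q$ the norm whose unit ball is
$\sigma_Q$. Using an Auerbach basis and the Hahn--Banach theorem, extend
$P_Q|_{Y\cap J}$ to a map $\tilde P_Q$ from $(Y,\|\cdot\|_a)$ into this span,
with norm at most $D$. Then $\lambda_Q=P_Q-\tilde P_Q$ vanishes on $Y\cap J$,
and $\lambda_QF-P_QF\in D\sigma_Q$ for $\|F\|_a\le1$.

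At a chain ending in a cube $Q$ with center $x_Q$, identify $P\in\cP$ with
the vector $(\ell(Q)^{|\beta|}\partial^\beta P(x_Q))_{|\beta|<k}$. The norm
of this vector is comparable to $|P|_Q$. By Taylor's formula, the change of
coordinates from $t^-$ to $t$ satisfies \eqref{class}, with degrees $|\beta|$
and $Z_t=0$. By \eqref{proj}, we can apply Theorem \ref{filter} to each tree
of the forest, truncated at depth $N$, with $a_t=ca_{Q_t}$ and
$\cU=\{(P_{Q_t}u)_t:u\in U\}$. Filtering the field $(\lambda_{Q_t}F)_t$ gives
the required maps for $|t|\le N$. For each $t$ they are bounded independently
of $N$, so a diagonal subsequence converges.
\end{proof}

All elements of $Y\cap J$ vanish on $E$ outside one negligible set. Hence, by
Lemma \ref{points}(i), the maps $H_t=G_t$ satisfy
\begin{equation}\label{H}
|H_tF-H_{t^-}F|_{Q_t}\le ca_{Q_t},\qquad
|H_tF(x)-\bar F(x)|\le c\sum_{i\ge|t|}a_i(x)\quad\text{a.e.\ on }E\cap Q_t^*
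\end{equation}
for $\|F\|_a\le1$. Given any linear maps $H_t:Y\to\cP$ which vanish on
$Y\cap J$ and satisfy \eqref{H}, define
\begin{equation}\label{T}
TF=\sum_Q\varphi_QV_QF,\qquad V_Q=\sum_{Q_t=Q}\pi(t)(H_t-H_{t^-}).
\end{equation}
Then $|V_QF|_Q\le ca_Q\|F\|_a$, and $T=0$ on $Y\cap J$. By \eqref{refine},
the sum over the levels $0,\dots,j$ is the convex combination
$\sum_{|t|=j}\pi(t)\varphi_{Q_t}H_tF$. So \eqref{H} and Lemma
\ref{points}(ii) give $\overline{TF}=\bar F$ a.e.\ on $E$. Thus $T$ is
admissible provided that it takes values in $X$.

\subsection{From finite families to a single operator}

\begin{prop}\label{criterion}
Let $1\le r<\infty$. Suppose that for all $N$ and all $F_1,\dots,F_N\in X$
there is an admissible map $T$ on their span such that
\begin{equation}\label{average}
\sum_\nu\|TF_\nu\|_X^r\le C\sum_\nu\|F_\nu\|_X^r .
\end{equation}
Then there is a linear extension operator $X|_E\to X$ of norm at most
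$(3C)^{1/r}$.
\end{prop}

The proof requires a compactness property, which also shows that $J$ is
closed.

\begin{lem}\label{compact}
For $F\in X$ and $L\ge0$, the set $\{G\in F+J:\|G\|_X\le L\}$ is compact in
$L^1_{\rm loc}$.
\end{lem}

\begin{proof}
By \eqref{Lambda},
$\|G-\sum_{Q\in\cD_j}\varphi_QP_QG\|_p\le c2^{-j\alpha}\|G\|_X$. Together
with Fatou's lemma, this shows that closed balls of $X$ are compact in
$L^1_{\rm loc}$. It remains to prove that $u\in J$ whenever $u$ is the
$L^1_{\rm loc}$-limit of a bounded sequence $u_l\in J$.

In setting (T3), Lemma \ref{points} and \eqref{level} give
$\|\sum_{Q\in\cD_j}\varphi_QP_Qu_l\|_{L^p(S)}\le c2^{-js}\sup_l\|u_l\|_X$.
This bound passes to $u$, and we let $j\to\infty$. Setting (T2) is treated in
the same way, with the supremum over $E$.

In setting (T1), the functions
$g_l=\sup_Q\ell(Q)^{-\alpha}\omega_Q(u_l)\chi_Q$ are bounded in $L^p$. By
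reflexivity and Mazur's lemma, suitable convex combinations of their tails
converge in $L^p$, and a subsequence of these has a majorant $g\in L^p$.
Passing to the same combinations of the $u_l$, we may assume that
$\omega_Q(u_l)\le a_Q:=\ell(Q)^\alpha\fint_Qg$ for all $l$. Then
$|P_Qu_l(x)|\le c\sum_{i\ge j}a_i(x)$ for $Q\in\cD_j$ and a.e.\
$x\in E\cap Q^*$. Let $l\to\infty$ and then $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Let $F_1,\dots,F_N$ be unit vectors. Consider the set of all $y\in\R^N$ for
which some admissible $T$ on their span satisfies
$\|TF_\nu\|^r\le y_\nu$ for every $\nu$. This set is convex, since the
admissible maps form a convex set. If it were disjoint from
$\{\max_\nu y_\nu<3C\}$, separation would give a probability vector $\mu$
with $\mu\cdot y\ge3C$ on it. But \eqref{average}, applied to the functions
$(\mu_\nu+1/N)^{1/r}F_\nu$, produces a point with $\mu\cdot y\le2C$. Hence
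every finite set $\mathcal F\subset X$ has an admissible map on its span with
$\|TF\|\le(3C)^{1/r}\|F\|$ for all $F\in\mathcal F$.

By Lemma \ref{compact}, the product
$\prod_{F\in X}\{G\in F+J:\|G\|\le(3C)^{1/r}\|F\|\}$ is compact. Regard its
elements as maps $T:X\to X$. The conditions $T(xF+yG)=xTF+yTG$ for
$x,y\in\R$, and $Tu=0$ for $u\in J$, are closed. We have shown that any
finitely many of them can be met, so some $T$ meets them all. Then
$\Ext(F|_E):=TF$ is well defined and has the stated properties.
\end{proof}

\section{Extension theorems}\label{theorems}

\subsection{Triebel--Lizorkin spaces}

\begin{thm}\label{thF}
Let $\alpha>0$, $1<p<\infty$ and $1\le q\le\infty$. For every $E\subset\R^n$
there is a linear extension operator $F^\alpha_{pq}|_E\to F^\alpha_{pq}$
whose norm is bounded independently of $E$. The same holds for the traces in
setting {\rm(T3)}. In particular, for every $d$-set $S$ with $0<d<n$ and
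$s=\alpha-(n-d)/p>0$, there is a bounded linear extension operator
$\mathbb B^s_{pp}(S)\to F^\alpha_{pq}$.
\end{thm}

We shall verify \eqref{average} with $r=p$. Fix
$F_1,\dots,F_N\in F^\alpha_{pq}$, not all zero, and let $Y$ be their span.
Put
\[
g_0=\sup_Q\ell(Q)^{-\alpha}\Big(\sum_\nu\omega_Q(F_\nu)^p\Big)^{1/p}\chi_Q .
\]
Following Rubio de Francia \cite{R}, form
$\sum_{l\ge0}(2\|M\|_{L^p\to L^p})^{-l}M^lg_0$. Multiply this function by a
large constant and round it up to a power of $2$. The result is a function
$g$ with values in $2^{\mathbb Z}\cup\{\infty\}$ such that $Mg\le cg$
everywhere and $\|g\|_p^p\le c\sum_\nu\|F_\nu\|^p$. Define
\[
g_Q=\min_{Q^*}g\in2^{\mathbb Z},\qquad a_Q=\ell(Q)^\alpha g_Q .
\]
Then $g_Q\simeq\fint_{3Q^*}g$, and $g_R\le g_Q\le cg_R$ if $R\to Q$. Also
$a\in\ff_{p\infty}$, so a.e.\ point of $E$ is good for $a$. If the constant
above is large enough, then
\begin{equation}\label{dominate}
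\Big(\sum_\nu\omega_Q(F_\nu)^p\Big)^{1/p}\le a_Q .
\end{equation}
Let $U$ and $G_t$ be as in Section \ref{weighted}.

The choice $H_t=G_t$ would only give a bound in $F^\alpha_{p\infty}$. To
improve it, we separate the cubes which are close to $E$, as measured by $a$,
from the others. Let $Q_i(x)\in\cD_i$ be the cube containing $x$, and put
\[
\tau_j(x)=\sum_{i\ge j}a_{Q_i(x)}\simeq\sum_{i\ge j}a_i(x).
\]
Note that $\tau_{j}\le2^\alpha\tau_{j+1}$. For $Q\in\cD_j$, let
$m_Q\in[0,\infty]$ be the largest number such that $\tau_j\ge m_Q$ a.e.\ on
$E\cap Q^*$. There is a constant $c_1$ such that $m_R\le m_Q+c_1a_R$ whenever
$R\to Q$. Fix $\kappa$ with $2^\alpha(\kappa-c_1)\ge\kappa+1$ and put
\[
\rho_Q=(m_Q-\kappa a_Q)_+ .
\]
We call $Q$ \emph{active} if $\rho_Q=0$. For $R\to Q$ we obtain
\begin{equation}\label{rho}
\rho_R\le\rho_Q+ca_Q,\qquad\text{and}\qquad
\rho_R+a_Q\le\rho_Q\quad\text{if $g_R=g_Q$ and $R$ is inactive}.
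\end{equation}
Indeed, in the latter case
$\rho_R\le m_Q-2^\alpha(\kappa-c_1)a_Q\le m_Q-(\kappa+1)a_Q$.

Set $\gamma_Q=g_Q$ for active cubes and $\gamma_Q=\frac32g_Q$ for inactive
ones. Then $\gamma_Q$ determines both $g_Q$ and whether $Q$ is active. By
\eqref{rho}, if $R\to Q$, then either $\gamma_Q=\gamma_R$ or
$\gamma_Q\ge\frac43\gamma_R$. Let
\[
\cG=\cD_0\cup\{Q:\gamma_Q\ne\gamma_R\text{ for some }R\to Q\}.
\]
Let $\cS$ consist of the cubes within distance $L$ of $\cG$ in the undirected
graph with edges $R\to Q$. The integer $L=L(n,k)$ is chosen in Lemma
\ref{small}. Finally, put
\[
\tilde a_Q=\sum_{Q'\in\cS,\ Q'\subset Q}\frac{|Q'|}{|Q|}\,a_{Q'},\qquad
\hat a_Q=\tilde a_Q+\sum_{R\to Q}\tilde a_R .
\]

\begin{lem}\label{sparse}
We have $\|\hat a\|_{\ff_{p1}}\le c\|g\|_p$.
\end{lem}

\begin{proof}
If $j\ge2$ and $R\to Q_j(x)$, then $Q_{j-2}(x)\to R$, because
$3Q_j(x)^*\subset Q_{j-2}(x)^*$. Hence
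$\gamma_{Q_j(x)}\ge\frac43\gamma_{Q_{j-2}(x)}$ whenever $Q_j(x)\in\cG$. The
sequence $\gamma_{Q_j(x)}$ is non-decreasing and bounded by $\frac32g(x)$.
Summing a geometric series, we get $\sum_{Q\in\cG}g_Q\chi_Q\le cg$. So the
restriction of $a$ to $\cG$ has $\ff_{p1}$-norm at most $c\|g\|_p$.

Up to a constant, $\hat a$ is dominated by the image of this restriction
under a composition of three operations $b\mapsto b'$ of two types. In the
first type, $b'_Q$ is the sum of $b$ over the cubes within a fixed graph
distance of $Q$. In the second, $b'_Q=\sum_{Q'\subset Q}|Q'|b_{Q'}/|Q|$. As
$\alpha>0$, both types satisfy
\[
\int\psi\sum_Q\ell(Q)^{-\alpha}b'_Q\chi_Q\le
c\int M\psi\sum_Q\ell(Q)^{-\alpha}b_Q\chi_Q,\qquad\psi\ge0 .
\]
Since $M$ is bounded on $L^{p'}$, they are bounded on $\ff_{p1}$.
\end{proof}

\begin{lem}\label{small}
If $L$ is large enough, then $|P_Qu|_Q\le c\tilde a_Q$ for all $u\in U$ and
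all active $Q\notin\cS$.
\end{lem}

\begin{proof}
Let $Q\in\cD_j$. Every $Q'\in\cD_{j+L}$ contained in $Q$ is active and
satisfies $g_{Q'}=g_Q$. The subset of $E\cap(Q')^*$ where
$\tau_{j+L}<2\kappa a_{Q'}$ is not negligible, so it contains a point $x$
with $\bar u(x)=0$. By Lemma \ref{points},
$|P_Qu(x)|\le c\tau_j(x)\le ca_Q$. These points lie in $Q^*$, and every point
of $Q$ is within distance $(k+1)2^{-L}\ell(Q)$ of one of them. Markov's
inequality gives $|P_Qu|_Q\le ca_Q+c_{n,k}2^{-L}|P_Qu|_Q$. For large $L$ we
conclude, using \eqref{proj}, that
\begin{equation}\label{dense}
\fint_Q|u|\le ca_Q\qquad\text{for every active }Q\notin\cS .
\end{equation}

Now consider the maximal cubes $Q'\in\cS$ contained in $Q$. The dyadic parent
of each is active and lies outside $\cS$, so
$\int_{Q'}|u|\le c|Q'|a_{Q'}$ by \eqref{dense}. If $x\in Q$ belongs to none
of these cubes, then \eqref{dense} applies to every $Q_i(x)$, $i\ge j$, and
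$a_{Q_i(x)}=2^{-i\alpha}g_Q\to0$. Hence $u=0$ at Lebesgue almost every such
point. It follows that $\fint_Q|u|\le c\tilde a_Q$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thF}]
We postpone the increments of $G_t$ as long as the numbers $\rho_Q$ allow.
Put $B_t=0$ if $|t|=0$. If $t$ ends with $R\to Q$, put
\[
B_t=\beta_t(B_{t^-}+G_t-G_{t^-}),\qquad
\beta_t=\min\Big\{1,\frac{\rho_Q}{\rho_R+a_Q}\Big\},
\]
where $\beta_t=1$ if $\rho_Q=\infty$. Let $H_t=G_t-B_t$. These maps are
linear and vanish on $Y\cap J$.

Suppose that $\|F\|_a\le1$. Since $|\cdot|_Q\le|\cdot|_R$, induction gives
$|B_tF|_Q\le c\rho_Q$, with the constant of Proposition \ref{fields}. In
particular $|B_tF|\le c\tau_{|t|}$ a.e.\ on $E\cap Q^*$. Moreover, for
$|t|\ge1$,
\[
H_t-H_{t^-}=(1-\beta_t)(B_{t^-}+G_t-G_{t^-}).
\]
If $\beta_t<1$, this and \eqref{rho} give
$|H_tF-H_{t^-}F|_Q\le c(\rho_R+a_Q-\rho_Q)\le ca_Q$. Thus \eqref{H} holds,
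and we define $T$ and $V_Q$ by \eqref{T}.

Let $W_Q=V_Q-\Lambda_Q$ for active $Q$, and $W_Q=V_Q$ otherwise. We claim
that
\begin{equation}\label{W}
|W_QF|_Q\le c\hat a_Q\qquad\text{if }\|F\|_a\le1 .
\end{equation}
We always have $|W_QF|_Q\le ca_Q$. This suffices if $Q$ or some $R\to Q$
belongs to $\cS$. In the remaining case $\gamma_R=\gamma_Q$ for all $R\to Q$.
If $Q$ is inactive, then \eqref{rho} gives $\beta_t=1$ for all chains ending
in $Q$, so $V_Q=0$. If $Q$ is active, then $B_t=B_{t^-}=0$ for these chains,
and
\[
W_QF=\sum_{Q_t=Q}\pi(t)\big[(G_tF-P_QF)-(G_{t^-}F-P_{Q_{t^-}}F)\big].
\]
Now \eqref{W} follows from Proposition \ref{fields} and Lemma \ref{small}.

By \eqref{dominate}, we may apply \eqref{W} to $F=\sum x_\nu F_\nu$ whenever
$\|x\|_{\ell^{p'}}\le1$. Duality in each of the finitely many coordinates of
$\cP$ yields
\[
\Big(\sum_\nu|W_QF_\nu|_Q^p\Big)^{1/p}\le c\hat a_Q .
\]
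By \eqref{atoms}, \eqref{Lambda}, Minkowski's inequality and Lemma
\ref{sparse},
\begin{align*}
\sum_\nu\|TF_\nu\|^p_{F^\alpha_{pq}}
&\le c\sum_\nu\|F_\nu\|^p_{F^\alpha_{pq}}
+c\sum_\nu\|(|W_QF_\nu|_Q)\|^p_{\ff_{p1}}\\
&\le c\sum_\nu\|F_\nu\|^p_{F^\alpha_{pq}}+c\|\hat a\|^p_{\ff_{p1}}
\le c\sum_\nu\|F_\nu\|^p_{F^\alpha_{pq}} .
\end{align*}
So $T$ is admissible and satisfies \eqref{average} with a constant
independent of $E$. Proposition \ref{criterion} gives the operator, and
Theorem \ref{trace} gives the last assertion.
\end{proof}

Let $L^{m,p}$ be the homogeneous Sobolev space, with seminorm
$\|\nabla^mF\|_p$. Its traces are defined locally, as in (T1).

\begin{cor}\label{sobolev}
Let $m\in\N$, $1<p<\infty$ and $E\subset\R^n$. Both $W^{m,p}|_E$ and
$L^{m,p}|_E$ admit linear extension operators of norm at most $c(m,n,p)$.
\end{cor}

\begin{proof}
For $W^{m,p}=F^m_{p2}$, Theorem \ref{thF} gives an operator $\Ext$. For
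$L^{m,p}$, suppose first that $E$ is bounded. By dilation we may assume that
$E\subset Q(0,1)$. Let $\Pi$ be a projection of $W^{m,p}|_E$ onto the traces
of polynomials of degree less than $m$, with norm at most $c(m,n)$. Lift
$\Pi f$ linearly to such a polynomial $\lambda f$. Poincar\'e's inequality
and a cutoff give $\|f-\Pi f\|_{W^{m,p}|_E}\le c\|f\|_{L^{m,p}|_E}$. Hence
$f\mapsto\lambda f+\Ext(f-\Pi f)$ is the required operator.

For general $E$, let $T_l$ be the operator just constructed for
$E_l=E\cap Q(0,l)$, $l\in\N$. Let $\cP^0$ be the space of polynomials of
degree less than $m$ with zero trace on $E$. For some $l_0$, vanishing on
$E_{l_0}$ already defines $\cP^0$. Subtract from $T_lf$ its
$L^2(Q(0,1))$-projection onto $\cP^0$. By Poincar\'e's inequality, $T_lf$ is
the sum of a polynomial and a function bounded in $W^{m,p}_{\rm loc}$
uniformly in $l$. For $l\ge l_0$ the polynomial is bounded too, since its
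trace on $E_{l_0}$ and its projection onto $\cP^0$ are bounded. The
$L^1_{\rm loc}$-limit of $T_lf$ along a free ultrafilter is linear in $f$ and
satisfies the required bound. It has trace $f$ by Lemma \ref{compact},
applied after a cutoff.
\end{proof}

\subsection{Besov spaces}

\begin{thm}\label{thB}
{\rm(i)} Let $\alpha>0$ and $1<p\le\infty$. For every $E\subset\R^n$, the
space $B^\alpha_{pp}|_E$ admits a linear extension operator whose norm is
bounded independently of $E$.

{\rm(ii)} Let $0<d<n$, $1\le p,q<\infty$ and $s=\alpha-(n-d)/p>0$. The space
$B^\alpha_{pq}|_S$ admits a bounded linear extension operator for every
$d$-set $S$ if and only if $q=p$, or $d>n-1$, or $s<1$.
\end{thm}

\begin{proof}
For $1<p=q<\infty$, use Theorem \ref{thF}. For $p=q=\infty$, take
$a_Q=\ell(Q)^\alpha$ and $H_t=G_t$ in \eqref{T}. Then $\|T\|\le c$ on every
$Y$, and Proposition \ref{criterion} applies.

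For $p=q=1$ in (ii), given $F_1,\dots,F_N$ not all zero, choose a positive
sequence $a\ge\sum_\nu\omega(F_\nu)$ with
$\|a\|_{\bb_{11}}\le2\sum_\nu\|F_\nu\|$, and again take $H_t=G_t$. Testing
with $F=\sum\pm F_\nu$ gives $\sum_\nu|V_QF_\nu|_Q\le ca_Q$. By
\eqref{atoms}, this implies \eqref{average} with $r=1$.

The case $d>n-1$ of (ii) is the trace theorem of \cite{IV}. The case $s<1$ is
that of \cite[Chapters V--VI]{JW}, since then the jets consist of the
function alone. Necessity is proved in the next section.
\end{proof}

\section{A counterexample for $q\ne p$}\label{counter}

\begin{prop}\label{no}
Let $0<d\le n-1$, $1\le p,q<\infty$, $q\ne p$ and $s=\alpha-(n-d)/p\ge1$.
There is a $d$-set $S$ such that $B^\alpha_{pq}|_S$ has no bounded linear
extension operator.
\end{prop}

The set consists of blocks on which the function $x_n$ can be extended either
at coarse scales or at one fine scale. The better choice for a single block
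will be the worse choice for a large group of blocks.

Fix a compact $d$-set $S_0\subset[0,1]^{n-1}\times\{0\}$, for instance a
product of Cantor sets or the whole face. Let $l\ge2$, $r=2^{-l}$ and
$0<h\le r$. Choose a maximal $10kr$-separated set $Z\subset S_0$, and put
\[
W=Z+rS_0,\qquad
S(l,h)=(W+h\ee_n)\cup\bigcup_{i=1}^k(W+3ir\ee_1).
\]
These are $d$-sets with constants independent of $l$ and $h$, and their
measures are comparable to $1$. For radii up to a multiple of $r$ this
follows by scaling, and for larger radii by counting the points of $Z$. The
set $W+h\ee_n$ has distance at least $2r$ from the rest of $S(l,h)$.

\begin{lem}\label{lower}
If $F\in B^\alpha_{pq}$ has trace $x_n$ on $S(l,h)$, then the numbers
$b_j=b_j(F,S(l,h))$ satisfy
\[
1\le c\sum_{j\le l}2^{j(1-s)}b_j+ch^{-1}\sum_{j\ge l-2}2^{-js}b_j .
\]
\end{lem}

\begin{proof}
For $y\in W$ put $y_0=y+h\ee_n$ and $y_i=y+3ir\ee_1$, $1\le i\le k$. Let
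$Q\in\cD_{l-2}$ contain $y_0$. Then $Q^*$ contains $y$ and all the $y_i$. The
functional $\phi\mapsto\sum_{i=0}^k(-1)^i\binom ki\phi(y_i)$ takes the value
$h$ at $\bar F$ for a.e.\ $y$. At $P\in\cP$ it takes the value
$P(y_0)-P(y)$. By Lemma \ref{points},
\[
h\le c\sum_{i=0}^k\sum_{j\ge l-2}\omega_j(F,y_i)+h\max_{Q^*}|\nabla P_QF| .
\]
Telescoping over the dyadic ancestors of $Q$ bounds the maximum by
$c\sum_{j\le l}2^j\omega_j(F,y_0)$. Integrate over $y\in W$ and use
\eqref{level}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{no}]
For $N\in\N$ and an integer $L\ge N$, define
\[
\gamma=N^{\frac12(\frac1p-\frac1q)},\qquad
\mu=\big\|(2^{j(1-s)})_{0\le j\le L}\big\|_{\ell^{q'}}^{-1},\qquad
l_\nu=L+\nu,\qquad h_\nu=\gamma\mu2^{-l_\nu s},
\]
where $1\le\nu\le N$. Choose $L$ so large that $h_\nu\le2^{-l_\nu}$. This is
automatic if $q\le p$, since then $\gamma\mu\le1$. If $q>p$, it is possible
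because $q'<\infty$, so that $\mu2^{-L(s-1)}\to0$ as $L\to\infty$.

Translate the blocks $S(l_\nu,h_\nu)$, for all $N$ and $\nu$, along $\ee_1$
so that their mutual distances exceed $10k$. Their union $S$ is a $d$-set.
Fix $N$, and denote its blocks by $S_1,\dots,S_N$. Let $f_\nu$ be $x_n$ on
$S_\nu$ and zero elsewhere on $S$. All constants below are independent of
$N$.

\emph{Two extensions of $f_\nu$.} Let $\chi_{\nu,j}$ be the sum of the
$\varphi_Q$ with $Q\in\cD_j$ and $Q^*\cap S_\nu\ne\emptyset$. There are at
most $c2^{jd}$ such cubes, and $|x_n|_Q\le c2^{-j}$ for them if $j\le L$. By
the case of equality in H\"older's inequality, there are
$t_0,\dots,t_L\ge0$ with $\sum t_j=1$ and
$\|(t_j2^{j(s-1)})\|_{\ell^q}=\mu$. By \eqref{atoms}, the function
$\sum_jt_jx_n\chi_{\nu,j}$ is an extension of $f_\nu$ of norm at most $c\mu$.

A second extension is $h_\nu\sum\varphi_Q$, where the sum is over those
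$Q\in\cD_{l_\nu+k+1}$ for which $Q^*$ meets $S_\nu\cap\{x_n>0\}$. Its norm is
at most $ch_\nu2^{l_\nu s}=c\gamma\mu$.

The extensions of the first kind use the same levels for all $\nu$, while
those of the second kind use distinct levels. Hence, for all choices of
signs, the trace norms satisfy
\begin{equation}\label{upper}
\|f_\nu\|\le c\mu\min\{1,\gamma\},\qquad
\Big\|\sum_\nu\pm f_\nu\Big\|\le c\mu\min\{N^{1/p},\gamma N^{1/q}\}.
\end{equation}

\emph{Consequences of linearity.} Suppose that $\Ext$ is a bounded linear
extension operator. Put $b_{\nu,j}=b_j(\Ext f_\nu,S_\nu)$ and
$\beta_j=(\sum_\nu b_{\nu,j}^p)^{1/p}$. For independent random signs
$\eps_i$, the function $\Ext f_\nu$ is the expectation of
$\eps_\nu\Ext(\sum_i\eps_if_i)$. So $\omega_Q(\Ext f_\nu)$ is at most the
expectation of $\omega_Q(\Ext\sum_i\eps_if_i)$. Distinct blocks involve
distinct cubes, and therefore \eqref{upper} gives
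\begin{equation}\label{bounds}
\|(b_{\nu,j})_j\|_{\ell^q}\le c\mu\min\{1,\gamma\},\qquad
\|\beta\|_{\ell^q}\le c\mu\min\{N^{1/p},\gamma N^{1/q}\}.
\end{equation}
By Lemma \ref{lower}, we have $1\le c(\Phi_\nu+\Psi_\nu)$, where
\[
\Phi_\nu=\sum_{j\le2L}2^{j(1-s)}b_{\nu,j},\qquad
\Psi_\nu=\frac1{\gamma\mu}\sum_{j\ge l_\nu-2}2^{(l_\nu-j)s}b_{\nu,j}.
\]
Note also that $\|(2^{j(1-s)})_{j\le2L}\|_{\ell^{q'}}\le2/\mu$.

If $q<p$, then $\gamma\to0$ as $N\to\infty$, and $\Phi_\nu\le c\gamma$ by
\eqref{bounds}. For large $N$ all the $\Psi_\nu$ are therefore bounded from
below. Young's inequality gives
\[
N^{1/q}\le c\|\Psi\|_{\ell^q}\le c(\gamma\mu)^{-1}\|\beta\|_{\ell^q}
\le cN^{1/p}/\gamma .
\]
This means that $1\le c\gamma$, a contradiction.

If $q>p$, then $\gamma\to\infty$ and $\Psi_\nu\le c/\gamma$. For large $N$
all the $\Phi_\nu$ are bounded from below. Minkowski's and H\"older's
inequalities give
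\[
N^{1/p}\le c\|\Phi\|_{\ell^p}\le c\sum_{j\le2L}2^{j(1-s)}\beta_j
\le c\gamma N^{1/q}.
\]
This means that $\gamma\le c$, again a contradiction.
\end{proof}

\begin{rmk}\label{fails}
The same set, which is also defined for $q=p$, shows that the norm used in
\cite{IV} does not describe the trace when $d\le n-1$ and $s\ge1$. Indeed,
$f_\nu$ is affine on each block, so that norm of $f_\nu$ equals
$\|f_\nu\|_{L^p(S)}\le ch_\nu$. By Lemma \ref{lower}, the trace norm is at
least $c^{-1}\mu\min\{1,\gamma\}$. The ratio of the first norm to the second
is at most $cN2^{-N}$, which tends to zero.
\end{rmk}

\end{document}
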